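\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem*{thm}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\newcommand{\ip}[1]{\langle #1 \rangle}
\newcommand{\En}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lmin}{\lambda_{\min}}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\loss}{loss}

\begin{document}

\title{Unique Games in Time Subexponential in the Threshold Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

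\begin{abstract}
We give an algorithm for Unique Games whose running time is subexponential in the number of large eigenvalues of the constraint graph and polynomial in the alphabet size. Suppose that an instance with $n$ vertices and $k$ labels is $(1-\epsilon)$ satisfiable, and that its constraint graph has $R$ normalized eigenvalues above $1-\gamma$. For every $\alpha\le 1/2$, the algorithm runs in time $2^{O(R^\alpha)}+\poly(nk)$ and violates an $O(\sqrt{\epsilon_\alpha}+\epsilon_\alpha/\gamma)$ fraction of the constraints, where $\epsilon_\alpha=\frac{\epsilon}{\alpha}\log\frac1\alpha$. The earlier algorithms of Kolla, of Barak, Raghavendra and Steurer, and of Guruswami and Sinop take time at least exponential in $R$.

On arbitrary instances the algorithm satisfies $99\%$ of the constraints in time $\exp(n^{O(\epsilon\log(1/\epsilon))})+\poly(nk)$. This improves the bound $\exp(kn^{O(\epsilon^{1/3})})$ of Arora, Barak and Steurer.

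The main tool is a perturbation lemma: a small, efficiently computable change to the diagonal of a Laplacian leaves few eigenvalues near the bottom of its spectrum.
\end{abstract}

\newpage

\section{Introduction}

An instance of Unique Games consists of a constraint graph $G=(V,E)$ on $n$ vertices, a set of labels $[k]$, and a permutation $\pi_e$ of $[k]$ for each edge $e=(u,u')$. A labeling $\ell:V\to[k]$ satisfies $e$ if $\pi_e(\ell(u))=\ell(u')$. The instance is $(1-\epsilon)$ satisfiable if some labeling violates at most an $\epsilon$ fraction of the constraints, counted by weight.

Khot \cite{Khot} conjectured that for all $\epsilon,\delta>0$ and large enough $k$, it is NP-hard to tell $(1-\epsilon)$ satisfiable instances from those in which no labeling satisfies more than a $\delta$ fraction of the constraints. A proof was announced in September 2026 \cite{OpenAI}. We do not use it. NP-hardness leaves open how much time the problem needs and which instances need it, and the best known answers to both questions come from the spectrum.

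Kolla \cite{Kolla} considered the space $W$ spanned by the eigenvectors of the \emph{label-extended} graph with normalized eigenvalue above $1-\gamma$. For $\gamma>8\epsilon$, a search through $W$ takes time $2^{O(\frac\gamma\epsilon\dim W)}+\poly(nk)$ and finds a labeling that violates an $O(\frac{\epsilon}{\gamma-8\epsilon}+\epsilon)$ fraction of the constraints. Later work \cite{BRS,GS11,GS12} replaced $\dim W$ by the corresponding number $R\le\dim W$ for the constraint graph, known as its \emph{threshold rank}, and reached time $k^{O(R)}\poly(nk)$. All of these bounds are at least exponential in $R$. We show that any fixed power of $R$ suffices in the exponent, with no dependence on $k$ there.

\begin{thm}[Main]
Let $\mathcal U$ be a $(1-\epsilon)$ satisfiable instance of Unique Games with $k$ labels on a weighted graph $G$ with $n$ vertices. Let $0<\gamma\le1$, and let $R$ be the number of eigenvalues of the normalized adjacency matrix of $G$ that exceed $1-\gamma$. Let $0<\alpha\le1/2$ and $\epsilon_\alpha=\frac\epsilon\alpha\log\frac1\alpha$. In time $2^{O(R^\alpha)}+\poly(nk)$ one can find a labeling that satisfies a $1-O(\sqrt{\epsilon_\alpha}+\epsilon_\alpha/\gamma)$ fraction of the constraints.
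\end{thm}

The algorithm is deterministic and all hidden constants are absolute. The theorem is new even for $\gamma=1$ and the trivial bound $R\le n$. In that case it satisfies $99\%$ of the constraints of \emph{every} $(1-\epsilon)$ satisfiable instance in time
\[
\exp\big(n^{O(\epsilon\log(1/\epsilon))}\big)+\poly(nk).
\]
To our knowledge, the best previous exponent of $n$ was $O(\epsilon^{1/3})$ \cite{ABS,Steurer}.

The main new ingredient is a statement about matrices (Lemma~\ref{lem:gap}). Suppose that a symmetric matrix with negative off-diagonal entries has at most $R$ eigenvalues within $48\kappa$ of its smallest one. We show how to change each diagonal entry by at most $\kappa$ so that only $O(R^\alpha)$ eigenvalues lie within $\Omega(\kappa\alpha/\log\frac1\alpha)$ of the smallest one. This lemma takes the place of the graph decomposition in earlier subexponential algorithms.

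\subsection{Comparison to Other Work on Unique Games}

In polynomial time one can violate only an $O(\sqrt{\epsilon\log k})$ fraction of the constraints \cite{CMM}, or an $O(\epsilon/\gamma)$ fraction when $R=1$, that is, on expanders \cite{AKKSTV,MM}. Efficient algorithms are also known for affine constraints on graphs whose small-set expansion has a low-degree certificate \cite{BBKSS}.

For general $R$, subspace enumeration goes back to Kolla and Tulsiani \cite{KT} and Kolla \cite{Kolla}. Barak, Raghavendra and Steurer \cite{BRS} used a semidefinite programming (SDP) hierarchy to satisfy half of the constraints in time $2^{O(kR)}\poly(n)$ when $\gamma$ is a large multiple of $\epsilon$. Guruswami and Sinop \cite{GS11,GS12} obtained error $O(\epsilon/\gamma)$ in time $k^{O(R)}\poly(nk)$. Anderson, Hopkins, Rajaraman and Steurer \cite{AHRS} recently gave algorithms for 2-CSPs that are near-linear in the input size and remain exponential in a threshold rank.

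We pay for the smaller running time in two ways. The parameter $\epsilon$ becomes $\epsilon_\alpha$, which for fixed $\alpha$ costs a constant factor. There is also the term $\sqrt{\epsilon_\alpha}$, which matters only when $\gamma>\sqrt{\epsilon_\alpha}$. For fixed $\alpha$ and $\gamma\le\sqrt\epsilon$ we therefore match the error of \cite{Kolla,GS11} up to a constant. For $\gamma\gg\sqrt\epsilon$ those slower algorithms have smaller error than ours.

For arbitrary graphs, Arora, Barak and Steurer \cite{ABS} delete a few edges so that every remaining component has small threshold rank. In the form given by Steurer \cite[Theorem 5.6]{Steurer}, deleting a $\zeta$ fraction of the edges leaves $n^{O((\epsilon/\zeta^2)^{1/3})}$ eigenvalues above $1-\epsilon$ in each component. This gives time $\exp(kn^{O(\epsilon^{1/3})})$ for constant error, and the factor $k$ can be lowered to $\log k$ using \cite{GS12}. Moshkovitz and Shapira \cite{MS} showed that such decompositions cannot in general leave fewer than $n^{\epsilon/(\log\log n)^3}$ eigenvalues. We do not construct a decomposition of this kind. Our exponent $\epsilon\log(1/\epsilon)$ is within a logarithmic factor of the exponent $O(\epsilon)$ known for the easier Small-Set Expansion problem \cite{ABS}.

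\subsection{Overview of Our Techniques: Enumeration After Perturbation}

A good labeling corresponds to a function $y$ on the label-extended graph with small Rayleigh quotient for the Laplacian $L$. The algorithm of \cite{Kolla} approximates $y$ inside one large subspace. We instead approximate a \emph{piece} $fy$, where $f$ is a positive weight function, inside one of polynomially many small subspaces. A piece is enough to label part of the graph, and we repeat on the rest.

The weight $f$ is the bottom eigenvector of a diagonal perturbation of $L$, and the small subspace is spanned by the lowest eigenvectors of that perturbation. We find the perturbation by local search. While too many eigenvalues lie near the bottom, we extract from them a concentrated function of small Rayleigh quotient, and we lower the diagonal where that function lives. A single potential function accounts for all of these steps. This is the source of the gain over \cite{ABS}, where each level of a recursion cuts edges and pays for them separately.

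Two further steps complete the algorithm. To remove $k$ from the exponent, we first use an SDP and a random walk to restrict each vertex to $O(R)$ labels. To keep the threshold rank from growing as vertices are labeled, we pass to a Schur complement instead of an induced subgraph.

Several ideas come from earlier work. That many small eigenvalues force a small non-expanding set is due to \cite{ABS}, and the link between such sets and higher norms of eigenfunctions is from \cite{BBHKSZ}. Tensoring is used for Unique Games in \cite{AKKSTV}, and Lemma~\ref{lem:global} is the local-to-global principle of \cite{BRS}. Our SDP and the exchange argument that analyzes it are adapted from the ``crude SDP'' of Kolla, Makarychev and Makarychev \cite{KMM}. Our potential is a truncated version of the log-Sobolev functional \cite{Gross}, and the use of pieces follows the localization formula for Schr\"odinger operators \cite{CFKS}. Threshold rounding to a partial solution, followed by recursion, is as in \cite{Trevisan}.

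\subsection{Organization of the Paper}

Section~\ref{sec:prelim} fixes notation and collects standard facts. Section~\ref{sec:main} states the main theorem and a theorem on lists of subspaces. Subsection~\ref{sec:mainproof} derives the first from the second, and Subsection~\ref{sec:subspaces} proves the second, together with the perturbation lemma. Section~\ref{sec:arbitrary} treats arbitrary constraint graphs.

\section{Preliminaries}\label{sec:prelim}

\subsection{Spectra of Graphs}

Given positive weights $d$ on a finite set $X$, we write $\ip{f,g}=\sum_xd(x)f(x)g(x)$, $\norm f^2=\ip{f,f}$ and $\vol(T)=\sum_{x\in T}d(x)$. A \emph{Laplacian} is an operator $L$ on $\mathbb R^X$ that is self-adjoint for this inner product and has nonpositive off-diagonal entries and nonnegative row sums. If $c(x)$ denotes the row sums and $w(x,z)=-d(x)L(x,z)$, its \emph{energy} is
\begin{equation}\label{eq:energy}
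\En(f)=\ip{f,Lf}=\frac12\sum_{x\ne z}w(x,z)\big(f(x)-f(z)\big)^2+\sum_xd(x)c(x)f(x)^2 .
\end{equation}
For $Z\subseteq X$, the principal submatrix $L|_Z$ is again a Laplacian. We identify functions on $Z$ with functions on $X$ that vanish outside $Z$; the two energies then agree.

A weighted graph $H$ has symmetric weights $w_H\ge0$, possibly with loops, and degrees $d(x)=\sum_zw_H(x,z)>0$. Its random walk is $P_H(x,z)=w_H(x,z)/d(x)$, which has the same eigenvalues as the normalized adjacency matrix. Its Laplacian is $L_H=I-P_H$, with energy $\En_H$.

We write $\rk_\tau(L)$ for the number of eigenvalues of $L$ that are less than $\tau$. If $\Pi$ is the orthogonal projection onto the corresponding eigenfunctions, then
\begin{equation}\label{eq:markov}
\norm{f-\Pi f}^2\le\En(f)/\tau .
\end{equation}
Operators act on vector-valued functions coordinate by coordinate, and energies and squared norms are summed over the coordinates. For the values of such functions we use $\cdot$ and $|\cdot|$ for the Euclidean product and norm.

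\begin{lemma}[Local to global, cf.\ \cite{BRS}]\label{lem:global}
Let $\Xi$ be a vector-valued function on $X$ and let $K_x(z)=\Xi(x)\cdot\Xi(z)$. If $\Pi$ is an orthogonal projection of rank at most $R$, then $\sum_xd(x)\norm{\Pi K_x}^2\ge\norm{\Pi\Xi}^4/R$.
\end{lemma}

\begin{proof}
Let $K$ be the operator $f\mapsto\sum_xd(x)f(x)K_x$. The left side is the squared Hilbert--Schmidt norm of $\Pi K$, and $\norm{\Pi\Xi}^2=\tr(\Pi\cdot\Pi K)$. Apply Cauchy--Schwarz.
\end{proof}

Finally, let $A$ be self-adjoint with strictly negative off-diagonal entries, and put $w(x,z)=-d(x)A(x,z)$. By Perron--Frobenius, the smallest eigenvalue $E=\lmin(A)$ has a positive eigenfunction $f$, called the \emph{ground state}. For every $g$,
\begin{equation}\label{eq:ground}
\ip{fg,(A-E)(fg)}=\frac12\sum_{x\ne z}w(x,z)f(x)f(z)\big(g(x)-g(z)\big)^2 .
\end{equation}
To see this, subtract $\ip{fg^2,(A-E)f}=0$ from the left side and symmetrize.

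\subsection{The Label-Extended Graph}

We allow parallel edges and positive edge weights $w_e$, and assume that $k\ge2$ and that $G$ has no isolated vertices. View an edge $e=(u,u')$ as two opposite arcs of weight $w_e$, carrying $\pi_e$ and $\pi_e^{-1}$. Then $w_G(u,u')$ is the total weight of the arcs from $u$ to $u'$, and the edges have total weight $\vol(V)/2$. The label-extended graph $M$ has vertex set $V\times[k]$. The weight $w_M((u,a),(u',b))$ is the total weight of the arcs from $u$ to $u'$ whose permutation sends $a$ to $b$.

\begin{definition}
A weighted graph $H$ on $V\times[k]$ is a \emph{lift} of $G$ if $\sum_bw_H((u,a),(u',b))=w_G(u,u')$ for all $u,u',a$. A \emph{layer} is a subset of $V\times[k]$ with exactly one label for each vertex.
\end{definition}

In a lift, $d(u,a)=d(u)$, the $(u,u')$ block of $w_H$ is $w_G(u,u')$ times a doubly stochastic matrix, and the random walk projects to the random walk on $G$. The graph $M$ is a lift of $G$. An eigenfunction of $G$, copied to all labels, is an eigenfunction of $M$, which explains the inequality $R\le\dim W$.

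If a labeling violates at most an $\epsilon$ fraction of the constraints, then its layer $S$ satisfies
\begin{equation}\label{eq:planted}
\En_M(\one_S)\le\epsilon\vol(V),
\end{equation}
because each violated edge gives two edges of $M$ that leave $S$.

\subsection{Schur Complements}

Let $H$ be a weighted graph on $X$ and let $\emptyset\ne X'\subseteq X$. The graph $H^{X'}$ on $X'$ describes the random walk observed only while it is in $X'$. Its weight from $x$ to $z$ is $d(x)$ times the probability that the walk from $x$ is at $z$ when it first returns to $X'$. Discard the components of $H$ that miss $X'$, and let $X''$ be the set of remaining points outside $X'$. The new transition matrix is
\[
P_{X'X'}+P_{X'X''}(I-P_{X''X''})^{-1}P_{X''X'} .
\]
Thus $H^{X'}$ can be computed in polynomial time, its weights are symmetric and at least those of $H$, and its degrees are those of $H$. Its Laplacian is the Schur complement of $L_H$. Hence $\En_{H^{X'}}(f)$ is the minimum of $\En_H$ over all extensions of $f$ to $X$, and a minimizer $\tilde f$ can be chosen linearly in $f$.

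\begin{lemma}\label{lem:schur}
For every $\tau>0$ we have $\rk_\tau(L_{H^{X'}})\le\rk_\tau(L_H)$. If $\emptyset\ne V'\subseteq V$, then $M^{V'\times[k]}$ is a lift of $G^{V'}$.
\end{lemma}

\begin{proof}
The map $f\mapsto\tilde f$ is injective, preserves energy and does not decrease the norm. The first statement follows from the min-max principle. For the second, the walk on $M$ is in $V'\times[k]$ exactly when its projection is in $V'$.
\end{proof}

\subsection{Additional Notation}

We write $\log$ for the base 2 logarithm and $t_+=\max(t,0)$. A function used as an operator denotes the corresponding diagonal matrix. The parameters $\epsilon>0$, $\gamma$ and $\alpha$ are part of the input. Polynomial time, and the notation $\poly(nk)$, allow polynomial dependence on the input length, including $\log(1/\epsilon)$, $\log(1/\alpha)$ and the logarithm of the ratio between the largest and smallest degree. We count operations on real numbers, including $\exp$ and $\log$, at unit cost. As in \cite{Kolla}, an eigendecomposition is treated as a polynomial-time step.

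\section{Recovering Solutions from Small Subspaces}\label{sec:main}

We restate the main result in the notation above.

\begin{theorem}[Main]\label{thm:main}
Let $\mathcal U$ be a $(1-\epsilon)$ satisfiable instance with $k$ labels on a weighted graph $G$ with $n$ vertices. Let $0<\gamma\le1$, $R=\rk_\gamma(L_G)$, $0<\alpha\le1/2$ and $\epsilon_\alpha=\frac\epsilon\alpha\log\frac1\alpha$. There is a deterministic algorithm that runs in time $2^{O(R^\alpha)}+\poly(nk)$ and finds a labeling violating an $O(\sqrt{\epsilon_\alpha}+\epsilon_\alpha/\gamma)$ fraction of the constraints.
\end{theorem}

\begin{remark}
The time bound holds on every input. If the output is worse than the theorem promises, this certifies that the instance is not $(1-\epsilon)$ satisfiable.
\end{remark}

The spectral part of the proof is the following theorem, which makes no reference to Unique Games.

\begin{theorem}[Lists of subspaces]\label{thm:subspaces}
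Let $L$ be a Laplacian of norm at most $2$ on $N$ points. Let $R\ge2$, let $j=2^m$ for an integer $m\ge1$, and let $\epsilon>0$ and $\kappa=10^5jm\epsilon$. Suppose that $\rk_{49\kappa}(L)\le R$. In time polynomial in the input length, $R$ and $m$, one can compute at most $7N$ subspaces $Y_t$, each of dimension less than $2^{14}R^{3/j}$, with the following properties.
\begin{enumerate}
\item[(a)] Every $v\in Y_t$ satisfies $\En(v)\le4\kappa\norm v^2$.
\item[(b)] For every $y\ne0$ with $\En(y)\le\epsilon\norm y^2$, there are an index $t$ and a positive function $f$ such that $fy$ is within distance $\norm{fy}/10$ of $Y_t$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:mainproof}

\textbf{Proof Overview.} The algorithm works in rounds, and each round labels a nonempty set of vertices. In a round we compute polynomially many sets with $O(R)$ labels per vertex, one of which supports a low-energy part of the optimal layer. On each of these sets the label-extended graph has threshold rank $O(R^2)$, so Theorem~\ref{thm:subspaces} applies. We then enumerate the resulting subspaces and round each vector to a partial labeling.

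\subsubsection{Short Lists of Labels}

We first bound the threshold rank of a lift restricted to few labels. Related comparisons appear in \cite{ABS}, with a loss polynomial in $n$, and in \cite{AHRS}, for thresholds near zero in the adjacency spectrum. We use the Araki--Yamagami inequality \cite{AY}: real matrices $A,B$ of the same shape satisfy
\begin{equation}\label{eq:AY}
\norm{(A^TA)^{1/2}-(B^TB)^{1/2}}_F^2\le2\norm{A-B}_F^2 ,
\end{equation}
where $\norm\cdot_F$ is the Frobenius norm. The rectangular case follows from the square case by padding with zeros.

\begin{lemma}\label{lem:compare}
Let $H$ be a lift of $G$, and let $Z\subseteq V\times[k]$ contain at most $h$ labels of each vertex. Then $\rk_{\gamma/4}(L_H|_Z)\le2h\rk_\gamma(L_G)$.
\end{lemma}

\begin{proof}
Let $p=\rk_{\gamma/4}(L_H|_Z)$, and let $F:V\times[k]\to\mathbb R^p$ list $p$ orthonormal eigenfunctions with eigenvalue below $\gamma/4$. Let $F_u$ be the $k\times p$ matrix with rows $F(u,a)$, and put $Q_u=(F_u^TF_u)^{1/2}$. Each $Q_u$ has rank at most $h$, and $\sum_ud(u)Q_u^2=I$. As a vector-valued function on $V$, $Q$ has $\norm Q^2=p$.

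Permuting the rows of $F_u$ does not change $Q_u$. A doubly stochastic matrix is an average of permutation matrices, so \eqref{eq:AY} gives
\[
w_G(u,u')\norm{Q_u-Q_{u'}}_F^2\le2\sum_{a,b}w_H((u,a),(u',b))\,|F(u,a)-F(u',b)|^2 .
\]
Hence $\En_G(Q)\le2\En_H(F)\le\gamma p/2$. By \eqref{eq:markov}, the projection of $Q$ onto the eigenfunctions of $L_G$ with eigenvalue below $\gamma$ has squared norm at least $p/2$.

On the other hand, let $\phi$ be a function of unit norm on $V$, and let $T$ be a $p\times p$ matrix with $\norm T_F=1$. Since $Q_uT$ has rank at most $h$,
\[
\Big(\sum_ud(u)\phi(u)\tr(Q_uT)\Big)^2\le\sum_ud(u)\tr(Q_uT)^2\le h\sum_ud(u)\norm{Q_uT}_F^2=h .
\]
So each eigenfunction accounts for at most $h$ of the squared norm of $Q$, and $p/2\le h\rk_\gamma(L_G)$.
\end{proof}

\begin{lemma}\label{lem:lists}
Let $H$ be a lift of $G$, with $\rk_\gamma(L_G)\le R$ and $0<\epsilon\le\gamma/100$. In polynomial time one can compute sets $Z_x\subseteq V\times[k]$, for $x\in V\times[k]$, each containing at most $16R$ labels of each vertex, such that the following holds. For every layer $S$ with $\En_H(\one_S)\le\epsilon\vol(V)$, there are an $x$ and a nonzero function $y\ge0$ supported on $S\cap Z_x$ with $\En_H(y)\le224\epsilon\norm y^2$.
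\end{lemma}

\begin{proof}
Scale the weights so that $\vol(V)=1$. Consider the SDP that minimizes $\En_H(F)$ over all assignments of unit vectors $F(u,a)$ with $F(u,a)\perp F(u,b)$ for $a\ne b$. In terms of the free entries of the Gram matrix, the feasible region is bounded and contains a ball of inverse polynomial radius around the identity. So in polynomial time we can find a feasible $F$ within $\epsilon$ of the optimum \cite{GLS}. Put
\[
v_x(z)=\big(F(x)\cdot F(z)\big)^2,\qquad t=\frac{\ln(8R)}{28\epsilon},\qquad Z_x=\Big\{z:\ (e^{-tL_H}v_x)(z)>\frac1{16R}\Big\}.
\]
By Bessel's inequality, $\sum_av_x(u,a)\le1$ for every $u$. Because $H$ is a lift, $P_H$ preserves this bound and nonnegativity, and therefore so does $e^{-tL_H}=e^{-t}\sum_it^iP_H^i/i!$. Thus $Z_x$ has at most $16R$ labels of each vertex.

Now fix $S$. The edges leaving $S$ have total weight $\En_H(\one_S)\le\epsilon$. Replace $F(x)$, for all $x\in S$, by one new unit vector orthogonal to all the old ones. The result is feasible. The edges inside $S$ now contribute nothing, and those leaving $S$ contribute at most $2\epsilon$. Since $F$ is within $\epsilon$ of the optimum, the edges inside $S$ contribute at most $3\epsilon$ to $\En_H(F)$.

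Let $\Xi(x)=F(x)\otimes F(x)$ on $S$ and $\Xi=0$ elsewhere. On $S$ we have $|\Xi(x)-\Xi(z)|^2\le2|F(x)-F(z)|^2$, so $\En_H(\Xi)\le7\epsilon$, while $\norm\Xi=1$. Let $\Pi$ project onto the eigenfunctions of $L_H|_S$ with eigenvalue below $14\epsilon$. Then $\norm{\Pi\Xi}^2\ge1/2$ by \eqref{eq:markov}, and $\Pi$ has rank at most $2R$ by Lemma~\ref{lem:compare} with $h=1$. Since $\vol(S)=1$, Lemma~\ref{lem:global} gives an $x\in S$ for which the restriction $K_x$ of $v_x$ to $S$ satisfies $\norm{\Pi K_x}^2\ge1/(8R)$. Also $\norm{K_x}\le1$.

Let $\phi=e^{-tL_H|_S}K_x$. Comparing the power series term by term shows that $0\le\phi\le e^{-tL_H}v_x$. Moreover,
\[
\norm\phi^2\ge e^{-28\epsilon t}\norm{\Pi K_x}^2\ge(8R)^{-2}.
\]
The function $\lambda e^{-2\lambda t}$ is decreasing for $\lambda\ge28\epsilon$. Splitting the spectrum of $L_H|_S$ at $28\epsilon$ gives
\[
\En_H(\phi)\le28\epsilon\norm\phi^2+28\epsilon\,e^{-56\epsilon t}\le56\epsilon\norm\phi^2 .
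\]
Take $y=(\phi-\frac1{16R})_+$. It is supported on $S\cap Z_x$, and $\En_H(y)\le\En_H(\phi)$ by \eqref{eq:energy}. Finally $\norm{\phi-y}\le\frac1{16R}\le\norm\phi/2$, so $\norm y\ge\norm\phi/2$.
\end{proof}

\subsubsection{From Vectors to Partial Labelings}

Let $V'\subseteq V$ be the set of vertices not yet labeled, and let $H=M^{V'\times[k]}$. For a nonempty $T\subseteq V'$ and a labeling $\ell$ of $T$, let $\loss(T,\ell)$ be the total weight of the edges of $G$ inside $V'$ that either have exactly one endpoint in $T$, or lie inside $T$ and are violated by $\ell$.

Given a function $v$ on $V'\times[k]$, let $\ell(u)$ be a label maximizing $v(u,\cdot)$, and let $g(u)$ be the difference between the largest and the second largest entry of $v(u,\cdot)$. The \emph{threshold labelings} of $v$ are the restrictions of $\ell$ to the nonempty sets $T_s=\{u:g(u)^2>s\}$, for $s\ge0$. There are at most $n$ of them.

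\begin{claim}\label{cl:round}
Let $z\ge0$ be a function of unit norm supported on a layer of $V'\times[k]$. If $\norm{v-z}\le1/5$ and $\En_H(v)\le4\kappa\norm v^2$, then some threshold labeling of $v$ has $\loss(T,\ell)\le12\sqrt\kappa\,\vol(T)$.
\end{claim}

\begin{proof}
Let $a_u$ be the label of $u$ in the layer. Then
\[
g(u)\ge v(u,a_u)-\max_{a\ne a_u}v(u,a)\ge z(u,a_u)-\sqrt2\,|(v-z)(u,\cdot)| .
\]
So $\norm g\ge1-\sqrt2/5$, and $\norm v\le6/5\le2\norm g$.

For an edge $e=(u,u')$ inside $V'$, put $\Delta_e=\max_a|v(u,a)-v(u',\pi_e(a))|$. The weights of $H$ are at least those of $M$, so $\sum_ew_e\Delta_e^2\le\En_H(v)\le16\kappa\norm g^2$. We always have $|g(u)-g(u')|\le2\Delta_e$. If $\ell$ violates $e$, then $a=\ell(u)$ and $b=\pi_e^{-1}(\ell(u'))$ differ, and
\[
g(u)+g(u')\le\big(v(u,a)-v(u,b)\big)+\big(v(u',\pi_e(b))-v(u',\pi_e(a))\big)\le2\Delta_e .
\]
The set of $s$ for which $e$ counts in $\loss(T_s,\ell)$ has length $|g(u)^2-g(u')^2|$ if $\ell$ satisfies $e$, and length $\max(g(u)^2,g(u')^2)$ otherwise. In both cases this is at most $2\Delta_e(g(u)+g(u'))$. By Cauchy--Schwarz,
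\[
\int_0^\infty\loss(T_s,\ell)\,ds\le2\cdot4\sqrt\kappa\norm g\cdot\sqrt2\norm g\le12\sqrt\kappa\int_0^\infty\vol(T_s)\,ds .
\]
The last integral equals $\norm g^2>0$, so some nonempty $T_s$ is as claimed.
\end{proof}

\subsubsection{Subspace Enumeration: Assembling the Labeling}

For a subspace $Y$ of dimension $p$, let $\mathcal N(Y)$ consist of the vectors of norm at most $2$ whose coordinates in a fixed orthonormal basis are integer multiples of $1/(5\sqrt p)$. Every vector in the unit ball of $Y$ is within $1/10$ of $\mathcal N(Y)$. The integer coefficients have absolute values summing to at most $10p$, so $\mathcal N(Y)$ can be listed in $2^{O(p)}$ steps.

Let $j=2^m$ be the smallest power of two that is at least $6/\alpha$, and put $\kappa_0=224\cdot10^5jm\epsilon=O(\epsilon_\alpha)$.

\medskip
\noindent\texttt{Label-By-Pieces}$(\mathcal U)$. Start with $V'=V$. While $\delta=\vol(V')/\vol(V)$ is at least $196\kappa_0/\gamma$:
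\begin{enumerate}
\item Compute $H=M^{V'\times[k]}$ and the sets $Z_x$ of Lemma~\ref{lem:lists}, with $\epsilon/\delta$ in place of $\epsilon$.
\item For each nonempty $Z_x$, apply Theorem~\ref{thm:subspaces} to $L_H|_{Z_x}$, with $32R^2$ in place of $R$ and $224\epsilon/\delta$ in place of $\epsilon$. The corresponding value of $\kappa$ is $\kappa_0/\delta$.
\item Among the threshold labelings of all $v\in\mathcal N(Y)$, over all the subspaces $Y$ found, choose one minimizing $\loss(T,\ell)/\vol(T)$. Fix its labels and remove $T$ from $V'$. If there is no threshold labeling, leave the loop.
\end{enumerate}
Label the remaining vertices arbitrarily.
\medskip

We check that the calls are valid. By Lemma~\ref{lem:schur}, $H$ is a lift of $G^{V'}$ and $\rk_\gamma(L_{G^{V'}})\le R$. The loop condition gives $\epsilon/\delta\le\gamma/100$ and $49\kappa\le\gamma/4$. By Lemma~\ref{lem:compare}, $\rk_{49\kappa}(L_H|_{Z_x})\le32R^2$.

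Each subspace has dimension less than $2^{14}(32R^2)^{3/j}=O(R^\alpha)$, and there are at most $n$ rounds. The running time is thus $2^{O(R^\alpha)}\poly(nk)$. This has the stated form, since $ab\le a^2+b^2$.

Next consider one round. Let $S$ be the layer of an optimal labeling and let $S'=S\cap(V'\times[k])$. As $\one_S$ extends $\one_{S'}$, inequality \eqref{eq:planted} gives
\[
\En_H(\one_{S'})\le\epsilon\vol(V)=(\epsilon/\delta)\vol(V').
\]
Lemma~\ref{lem:lists} supplies a nonzero $y\ge0$, supported on $S'$ and on some $Z_x$, to which Theorem~\ref{thm:subspaces}(b) applies. The unit vector $z=fy/\norm{fy}$ is nonnegative, is supported on $S'$, and lies within $1/10$ of one of the subspaces $Y$. Hence it lies within $1/5$ of some $v\in\mathcal N(Y)$. By Theorem~\ref{thm:subspaces}(a) and Claim~\ref{cl:round}, the round finds a partial labeling with
\[
\loss(T,\ell)\le12\sqrt{\kappa_0/\delta}\,\vol(T).
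\]

Let $1=\delta_1>\delta_2>\cdots$ be the successive values of $\delta$. An edge violated by the output is counted in the loss of the first round that labels one of its endpoints, unless both endpoints remain at the end. Dividing by the total weight $\vol(V)/2$, the fraction of violated constraints is at most
\[
24\sqrt{\kappa_0}\sum_i\frac{\delta_i-\delta_{i+1}}{\sqrt{\delta_i}}+\frac{196\kappa_0}\gamma\le48\sqrt{\kappa_0}+\frac{196\kappa_0}\gamma ,
\]
where we bounded the sum by $\int_0^1\delta^{-1/2}d\delta=2$. This proves Theorem~\ref{thm:main}. \qed

\begin{remark}
The SDP is needed only to replace the label-extended graph by $G$. If we apply Theorem~\ref{thm:subspaces} directly to $L_H$, with $y=\one_{S'}$ and the rank bound of Lemma~\ref{lem:schur}, we obtain a purely spectral algorithm with the same error and running time $2^{O((\dim W)^\alpha)}+\poly(nk)$.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:subspaces}}\label{sec:subspaces}

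Each subspace comes from one application of the following lemma, whose proof we defer.

\begin{lemma}[Perturbation]\label{lem:gap}
Let $R\ge2$, let $j=2^m$ for an integer $m\ge1$, and let $\eta>0$ and $\kappa=28jm\eta$. Let $B$ be a symmetric $N\times N$ matrix whose off-diagonal entries are at most $-\xi<0$. Suppose that at most $R$ eigenvalues of $B$ are less than $\lmin(B)+48\kappa$. Then there is a diagonal matrix $U$ with $\norm U\le\kappa$ such that fewer than $2^{14}R^{3/j}$ eigenvalues of $B-U$ are at most $\lmin(B-U)+\eta$. It can be found in time polynomial in $N$, $R$, $m$ and $\log(2+(\norm B+\kappa)/\xi)$.
\end{lemma}

The lemma also applies to operators that are self-adjoint for weights $d$. Conjugation by $\sqrt d$ makes such an operator symmetric, and it preserves the spectrum, the signs of the entries and all diagonal matrices.

Let $\eta=\kappa/(28jm)$, so that $\eta\ge2800\epsilon$. Let $J$ be the orthogonal projection onto the constant functions, and put $L'=L+\epsilon(I-J)$. This is a Laplacian with $L\preceq L'\preceq L+\epsilon I$. After the conjugation, its off-diagonal entries are at most $-\epsilon\min_xd(x)/\vol(X)$.

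We build the subspaces one at a time, recording in a function $\rho_t$ how much each point has been used. Start with $\rho_0=0$. As long as $B_t=L'+\kappa\rho_t$ has $\lmin(B_t)\le\kappa$, do the following.
\begin{itemize}
\item Apply Lemma~\ref{lem:gap} to $B_t$ to obtain $U_t$. This is allowed because $B_t\succeq L$ and $\rk_{49\kappa}(L)\le R$.
\item Let $A_t=B_t-U_t$ and $E_t=\lmin(A_t)$, and note that $E_t\le2\kappa$. Output the span $Y_t$ of the eigenfunctions of $A_t$ with eigenvalue at most $E_t+\eta$.
\item Let $f_t$ be the ground state of $A_t$, scaled so that $\max_xf_t(x)=1$, and set $\rho_{t+1}=\rho_t+f_t^2$.
\end{itemize}
The dimension bound follows from the lemma. For $v\in Y_t$ we have
\[
\En(v)\le\ip{v,B_tv}\le(E_t+\eta+\kappa)\norm v^2\le4\kappa\norm v^2,
\]
which is (a). The rest of the theorem depends on a maximum principle.

\begin{claim}\label{cl:max}
At all times $T$ we have $\rho_T\le7$. Consequently, $\sum_{t<T}f_t(x)f_t(z)\le7$ for all $x,z$.
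\end{claim}

\begin{proof}
Let $\rho_T$ attain its maximum $\rho^*$ at $x$. By Cauchy--Schwarz, $\sum_{t<T}f_t(x)f_t(z)\le\rho^*$ for every $z$, with equality at $z=x$. Since $L'$ has nonpositive off-diagonal entries and nonnegative row sums,
\[
\sum_{t<T}f_t(x)(L'f_t)(x)=\sum_zL'(x,z)\sum_{t<T}f_t(x)f_t(z)\ge\rho^*\sum_zL'(x,z)\ge0 .
\]
The eigenvalue equation gives $L'f_t=(E_t+U_t-\kappa\rho_t)f_t\le\kappa(3-\rho_t)f_t$ pointwise. Therefore
\[
3\rho^*\ge\sum_{t<T}\rho_t(x)f_t(x)^2=\frac12\Big((\rho^*)^2-\sum_{t<T}f_t(x)^4\Big)\ge\frac12\big((\rho^*)^2-\rho^*\big),
\]
and so $\rho^*\le7$.
\end{proof}

Each step raises $\sum_x\rho_t(x)$ by at least one, so the process stops after $T\le7N$ steps. The claim also bounds $\norm{B_t}$, so every call to Lemma~\ref{lem:gap} takes polynomial time.

For (b), let $\En(y)\le\epsilon\norm y^2$, so that $\ip{y,L'y}\le2\epsilon\norm y^2$. The stopping condition gives
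\[
\kappa\norm y^2<\ip{y,B_Ty}\le2\epsilon\norm y^2+\kappa\sum_{t<T}\norm{f_ty}^2 ,
\]
whence $\sum_t\norm{f_ty}^2\ge\norm y^2/2$. All the $A_t$ have the same off-diagonal entries as $L'$. By \eqref{eq:ground}, Claim~\ref{cl:max} and \eqref{eq:energy},
\[
\sum_t\ip{f_ty,(A_t-E_t)(f_ty)}\le7\ip{y,L'y}\le28\epsilon\sum_t\norm{f_ty}^2 .
\]
So some $t$ has $\ip{f_ty,(A_t-E_t)(f_ty)}\le28\epsilon\norm{f_ty}^2$. The operator $A_t-E_t$ is positive semidefinite and is at least $\eta$ on $Y_t^\perp$. The squared distance from $f_ty$ to $Y_t$ is therefore at most $(28\epsilon/\eta)\norm{f_ty}^2\le\norm{f_ty}^2/100$. \qed

\subsubsection{Perturbation of the Spectrum: Proof of Lemma~\ref{lem:gap}}

Fix $R,j,m,\eta$ as in the lemma, and put
\[
r=\lceil2^{14}R^{3/j}\rceil,\qquad\sigma=\frac{\log R}{jm}.
\]
The next lemma, proved in Subsection~\ref{sec:sparse}, provides the improving step of the local search. In it, $\norm g_q=(\sum_x\mu(x)|g(x)|^q)^{1/q}$.

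\begin{lemma}\label{lem:sparse}
Let $\cL$ be a Laplacian with zero row sums, whose weights $\mu$ form a probability distribution on $N$ points. Suppose that $\cL$ has at least $r$ eigenvalues that are at most $\eta$, and that $\rk_{2j\eta}(\cL)\le R$. In time polynomial in $N$, $m$ and $\log(1/\min\mu)$, one can find $q\in\{4,8,\dots,2j\}$ and $g\ge0$ with
\[
\norm g_2=1,\qquad\En(g)\le q\eta,\qquad\norm g_1^2\le2^{-9-q\sigma}.
\]
\end{lemma}

Let $X$ be the index set of $B$, with the standard inner product. For a function $p$ on $X$ we write $p(T)=\sum_{x\in T}p(x)$. Shift $B$ so that $\lmin(B)=0$. Let $\Pi$ project onto the eigenvectors of $B$ with eigenvalue below $48\kappa$, and put $\nu(x)=\Pi(x,x)/R$. Then $\nu\ge0$ and $\nu(X)\le1$. Set
\[
b=14\log R,\qquad\theta=2\eta/\sigma,\qquad\text{so that}\qquad\theta b=\kappa .
\]
We look for $U$ of the form $\theta a$ with $a:X\to[-b,b]$. Starting from $a=0$, we decrease the potential
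\[
\Phi(a)=\lmin(B-\theta a)+\theta\sum_x\nu(x)2^{a(x)} .
\]
We have $\Phi(0)\le\theta$, and $\Phi\ge-\theta b$ always.

For the current $a$, let $A=B-\theta a$ and $E=\lmin(A)$, so that $|E|\le\kappa$. Let $f$ be the ground state of unit norm, and put $\mu=f^2$ and $\omega=\nu2^a$. If fewer than $r$ eigenvalues of $A$ are at most $E+\eta$, we output $U=\theta a$. Otherwise one of the following two moves lowers $\Phi$ by at least $\theta2^{-b-2}$.

\medskip\noindent\textbf{Lowering $a$.} Let $T_0=\{x:a(x)\ge1-b\text{ and }\omega(x)>4\mu(x)\}$. If $\omega(T_0)\ge2^{-b}$, subtract $1$ from $a$ on $T_0$. Using $f$ as a test vector, $\Phi$ changes by at most
\[
\theta\mu(T_0)-\theta\omega(T_0)/2\le-\theta\omega(T_0)/4\le-\theta2^{-b-2}.
\]

\medskip\noindent\textbf{Raising $a$.} Suppose instead that $\omega(T_0)<2^{-b}$. The points with $a(x)<1-b$ have total $\omega$-mass at most $2^{1-b}$. Hence
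\begin{equation}\label{eq:omega}
\omega(T)\le4\mu(T)+3\cdot2^{-b}\qquad\text{for all }T\subseteq X,
\end{equation}
and in particular $\omega(X)\le5$.

Define $\cL g=f^{-1}(A-E)(fg)$. This is a Laplacian for the weights $\mu$, with zero row sums and the same spectrum as $A-E$. Since $A-E\succeq B-2\kappa$ and $2j\eta\le\kappa$, we have $\rk_{2j\eta}(\cL)\le R$. Take $q$ and $g$ from Lemma~\ref{lem:sparse}, and put
\[
v=fg,\qquad s=4+q\sigma .
\]
Then $v$ is a unit vector with $\ip{v,Av}\le E+q\eta$, and $\norm g_1^2\le2^{-s-5}$. Also $s\le4+2\log R$, so
\begin{equation}\label{eq:room}
b-s\ge7+\log R .
\end{equation}

Let $T=\{x:g(x)>1/(4\norm g_1)\}$. The mass of $v^2=\mu g^2$ outside $T$ is at most $1/4$. By Markov's inequality, $\mu(T)\le4\norm g_1^2\le2^{-s-3}$. With \eqref{eq:omega} and \eqref{eq:room}, this gives
\begin{equation}\label{eq:cheap}
\omega(T)\le2^{-s}.
\end{equation}

We cannot add $s$ to $a$ on the set $Z=\{x:a(x)>b-s\}$, but $v$ has little mass there. Indeed, $\nu(Z)\le2^{s-b}\omega(X)\le5/(128R)$, and so
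\[
\norm{\one_Z\Pi v}^2\le\sum_{x\in Z}\Pi(x,x)=R\,\nu(Z)\le\frac1{16}.
\]
Further, $\ip{v,Bv}\le E+q\eta+\kappa\le3\kappa$, so $\norm{v-\Pi v}^2\le3\kappa/(48\kappa)=1/16$. Thus $\norm{\one_Zv}\le1/2$, and $v^2$ has mass at least $1/2$ on $T\setminus Z$.

Add $s$ to $a$ on $T\setminus Z$. The result still takes values in $[-b,b]$. Using $v$ as a test vector, together with \eqref{eq:cheap}, $\Phi$ changes by at most
\[
q\eta-\frac{\theta s}2+\theta2^s\omega(T)\le q\eta-(2\theta+q\eta)+\theta=-\theta .
\]

It follows that the search ends after at most $(b+1)2^{b+2}=O(R^{14}\log R)$ moves. To bound the time of a move, note that the largest entry of $f$ is at least $1/\sqrt N$. At every other point $x$, the eigenvalue equation gives $(A(x,x)-E)f(x)\ge\xi/\sqrt N$. Since $A(x,x)-E\le2(\norm B+\kappa)$, the quantity $\log(1/\min\mu)$ is within the bound allowed by the lemma. \qed

\subsubsection{Concentrated Functions of Low Energy: Proof of Lemma~\ref{lem:sparse}}\label{sec:sparse}

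Let $Y$ be spanned by $r$ orthonormal eigenfunctions with eigenvalue at most $\eta$, and let $F:X\to\mathbb R^r$ list their values. Then $\norm F^2=r$ and $\En(F)\le\eta r$. When $F(x)\ne0$, the function $\psi_x(z)=F(x)\cdot F(z)/|F(x)|$ lies in $Y$ and has $\norm{\psi_x}_2=1$. We first show that one of these functions has a large $2j$-norm.

\begin{claim}\label{cl:tensor}
Some $x$ satisfies $\norm{\psi_x}_{2j}\ge2^{9/2}R^{1/j}$.
\end{claim}

\begin{proof}
Let $\Xi(x)=F(x)^{\otimes j}/|F(x)|^{j-1}$, with $\Xi(x)=0$ if $F(x)=0$. Then $|\Xi(x)|=|F(x)|$. If $c$ is the cosine of the angle between $F(x)$ and $F(z)$, then $1-c^j\le j(1-c)$, and
\[
|\Xi(x)-\Xi(z)|^2=\big(|F(x)|-|F(z)|\big)^2+2|F(x)||F(z)|(1-c^j)\le j\,|F(x)-F(z)|^2 .
\]
So $\En(\Xi)\le j\eta r$. Let $\Pi$ project onto the eigenfunctions with eigenvalue below $2j\eta$. By \eqref{eq:markov}, $\norm{\Pi\Xi}^2\ge r/2$.

Obtain $\Xi'$ from $\Xi$ by setting it to zero wherever $|F(x)|^2<r/25$. Then $\norm{\Pi\Xi'}\ge(\frac1{\sqrt2}-\frac15)\sqrt r\ge\sqrt r/2$. If $\Xi'(x)\ne0$, then for every $z$,
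\[
\big(\Xi'(x)\cdot\Xi'(z)\big)^2\le|F(x)|^2\,(25/r)^{j-1}\,\psi_x(z)^{2j}.
\]
Lemma~\ref{lem:global} now gives
\[
\frac{r^2}{16R}\le\sum_{x,z}\mu(x)\mu(z)\big(\Xi'(x)\cdot\Xi'(z)\big)^2\le r\,(25/r)^{j-1}\max_x\norm{\psi_x}_{2j}^{2j}.
\]
Hence $\max_x\norm{\psi_x}_{2j}^{2j}\ge(r/25)^j/R$. Taking roots, $\max_x\norm{\psi_x}_{2j}\ge\frac{\sqrt r}5R^{-1/(2j)}\ge\frac{128}5R^{1/j}$, and $128/5>2^{9/2}$.
\end{proof}

For the $m$ values $q\in\{4,8,\dots,2j\}$, put $D_q=2^{\sigma+9/q}$. The product of all the $D_q$ is at most $2^{m\sigma+9/2}=2^{9/2}R^{1/j}$. We process $q=2j,j,\dots,4$ in turn, maintaining a nonzero $u\in Y$ with
\begin{equation}\label{eq:invariant}
\norm u_q/\norm u_2\ge D_4D_8\cdots D_q .
\end{equation}
By Claim~\ref{cl:tensor}, we can start with the $\psi_x$ of largest $2j$-norm. Stage $q$ has two steps.
\begin{enumerate}
\item While $\norm{\cL u}_q>2\eta\norm u_q$, replace $u$ by $\cL u$.
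\item If $\norm u_q\ge D_q\norm u_{q/2}$, output $q$ and $g=|u|^{q/2}/\norm u_q^{q/2}$. Otherwise go to stage $q/2$.
\end{enumerate}
The space $Y$ is invariant under $\cL$, and $\norm{\cL u}_2\le\eta\norm u_2$ on $Y$. So each replacement at least doubles the ratio in \eqref{eq:invariant}. That ratio never exceeds $(\min\mu)^{-1/2}$, which bounds the number of replacements. If step 2 gives no output, then \eqref{eq:invariant} holds for $q/2$. At $q=4$, the invariant forces an output.

The output satisfies $\norm g_2=1$ and
\[
\norm g_1^2=\big(\norm u_{q/2}/\norm u_q\big)^q\le D_q^{-q}=2^{-9-q\sigma}.
\]
To bound its energy we use the Stroock--Varopoulos inequality. For real $\beta<\beta'$ and even $q\ge2$, Cauchy--Schwarz gives
\[
\big(|\beta'|^{q/2}-|\beta|^{q/2}\big)^2\le\frac{q^2}4\Big(\int_\beta^{\beta'}|t|^{q/2-1}dt\Big)^2\le\frac{q^2}{4(q-1)}(\beta'-\beta)\big(\beta'^{\,q-1}-\beta^{q-1}\big),
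\]
and $\frac{q^2}{4(q-1)}\le\frac q2$. Summing over all pairs of points with the weights in \eqref{eq:energy}, and then using H\"older's inequality and step 1,
\[
\En\big(|u|^{q/2}\big)\le\frac q2\ip{\cL u,u^{q-1}}\le\frac q2\norm{\cL u}_q\norm u_q^{q-1}\le q\eta\norm u_q^q .
\]
Thus $\En(g)\le q\eta$. \qed

\section{Solving Unique Games on Arbitrary Graphs}\label{sec:arbitrary}

We now choose the parameters in Theorem~\ref{thm:main}, first with no assumption on the spectrum.

\begin{corollary}\label{cor:all}
There are absolute constants $c,C>0$ such that the following holds. Let $0<\zeta<1$ and $\tau=\epsilon/\zeta^2\le c$. Given any $(1-\epsilon)$ satisfiable instance with $n$ vertices and $k$ labels, one can satisfy a $1-\zeta$ fraction of the constraints in time
\[
2^{O(n^{C\tau\log(1/\tau)})}+\poly(nk).
\]
\end{corollary}

\begin{proof}
Take $\gamma=1$, use $R\le n$, and set $\alpha=C\tau\log(1/\tau)$. If $c$ is small enough in terms of $C$, then $\tau\le\alpha\le1/2$. Hence $\epsilon_\alpha\le\zeta^2/C$, and the error in Theorem~\ref{thm:main} is $O(\zeta/\sqrt C)$. This is at most $\zeta$ for large $C$.
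\end{proof}

The exponent $\tau\log(1/\tau)$ replaces the exponent $\tau^{1/3}$ that comes from the decomposition in \cite{ABS,Steurer}. Taking $\zeta=1/100$ gives the bound stated in the introduction. The same calculation works at every threshold.

\begin{corollary}\label{cor:threshold}
There are absolute constants $c,C>0$ such that, whenever $\epsilon\le c\gamma$ and $\gamma\le1$, one can satisfy $99\%$ of the constraints of a $(1-\epsilon)$ satisfiable instance in time $2^{O(R^\alpha)}+\poly(nk)$, where $R=\rk_\gamma(L_G)$ and $\alpha=C\frac\epsilon\gamma\log\frac\gamma\epsilon$. In particular, the time is polynomial if $R\le(\log n)^{1/\alpha}$.
\end{corollary}

\begin{proof}
For small $c$ we have $\epsilon/\gamma\le\alpha\le1/2$, so $\epsilon_\alpha\le\gamma/C$ and the error is $O(1/\sqrt C)$.
\end{proof}

Thus, for fixed $\gamma$ and any fixed power of $\log n$, every graph with at most that many eigenvalues above $1-\gamma$ admits a polynomial-time algorithm, for all alphabet sizes, once $\epsilon$ is a small enough constant. On such graphs the bounds of \cite{Kolla,BRS,GS12} are at best quasi-polynomial.

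We do not know whether the factor $\log(1/\alpha)$ in $\epsilon_\alpha$ is necessary. It comes from the $m$ stages in the proof of Lemma~\ref{lem:sparse}. We also do not know how to remove the term $\sqrt{\epsilon_\alpha}$. Doing so for $\gamma=1$ and $k=2$ would give a constant-factor approximation for \textsc{Min UnCut} in time $2^{O(n^\alpha)}$, for every fixed $\alpha>0$.

\end{document}
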